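\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand\R{\mathbf R}
\newcommand\C{\mathbf C}
\newcommand\Z{\mathbf Z}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cI{\mathcal I}
\newcommand\cK{\mathcal K}
\newcommand\cZ{\mathcal Z}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem*{introtheorem}{Theorem \ref{main}}
\newtheorem*{introcorollary}{Corollary \ref{isotopy}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Compact Dupin hypersurfaces]{Compact Dupin hypersurfaces with four
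principal curvatures and unequal multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An isoparametric hypersurface in $S^n$ with four principal curvatures can be
deformed through compact proper Dupin hypersurfaces by means of the quadrics
that contain its focal submanifolds. We prove that every compact connected
proper Dupin hypersurface with four principal curvatures, whose multiplicities
are not all equal, is Lie equivalent to one of these explicit deformations.
Nothing is assumed about the Lie curvature. This completes the classification
of compact proper Dupin hypersurfaces in $S^n$ for all $n\ne5,7,9,13$, and
shows that each of them is isotopic to an isoparametric hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

A hypersurface $M$ of $S^n$ is \emph{proper Dupin} if the number $g$ of its
distinct principal curvatures is constant, and each principal curvature is
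constant along the leaves of its principal foliation. Isoparametric
hypersurfaces have this property, and so do their images under Lie sphere
transformations \cite{Pi}. The main global problem of the theory is to find
all compact examples.

Thorbergsson \cite{Th} proved that a compact connected proper Dupin
hypersurface is embedded, that $g=1,2,3,4$ or $6$, and that the multiplicities
satisfy $m_i=m_{i+2}$, with indices modulo $g$. For $g\le3$ it is Lie
equivalent to an isoparametric hypersurface, by Cecil and Ryan \cite{CR} and
Miyaoka \cite{Mi1}. If $g=4$ or $6$ and all multiplicities are equal, their
value is $1$ or $2$, and they are always equal when $g=6$ \cite{GH,St}. These
four cases occur in $S^5,S^9,S^7$ and $S^{13}$. There remain the infinitely
many cases with $g=4$ and multiplicities $m,m',m,m'$, where $m<m'$. They are
the subject of this paper.

The isoparametric hypersurfaces with $g=4$ have been classified by Cecil, Chi
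and Jensen \cite{CCJ1}, Immervoll \cite{Im} and Chi (see \cite{Chi}). They are
the Clifford examples of Ferus, Karcher and M\"unzner \cite{FKM} and two
homogeneous families with multiplicities $(2,2)$ and $(4,5)$. Pinkall and
Thorbergsson \cite{PT} and Miyaoka and Ozawa \cite{MO} found compact proper
Dupin hypersurfaces that are not Lie equivalent to any of these, because the
cross-ratio of their principal curvatures, the Lie curvature, is not constant.
The classification theorems in the literature therefore assume constant Lie
curvature. Miyaoka \cite{Mi2} obtained Lie equivalence to an isoparametric
hypersurface under further conditions on the leaves, and Cecil, Chi and Jensen
\cite{CCJ2} obtained it when $m=1$. See \cite{Ce2} for a recent survey.

We make no such assumption. An isoparametric family with multiplicities
$(m,m')$ consists of the level sets in $S^n$ of a quartic form $\Phi$ on
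$\R^{n+1}$, $n=2(m+m')+1$, which we normalize by
\begin{equation}\label{CM}
|\nabla\Phi|^2=16|x|^2\Phi,\qquad \Delta\Phi=8(m+1)|x|^2 .
\end{equation}
Its focal submanifolds are $\{\Phi=0\}$ and $\{\Phi=1\}$. Let $\cI_1(\Phi)$
and $\cI_2(\Phi)$ be the spaces of symmetric matrices whose quadratic forms
vanish on the first and on the second of them. Choose
\begin{enumerate}
\item[(i)] $D\in\cI_2(\Phi)$ of operator norm less than $1$, and put $C=I-D^2$;
\item[(ii)] either $R=0$ and $a=0$, or $R\in\cI_1(\Phi)$ with $R^2=I$ and a
number $a\ge0$.
\end{enumerate}
The oriented spheres of $S^n$ are the points $[x,z]$ of the Lie quadric
$|x|^2=|z|^2$, where $x\in\R^{n+1}$ and $z\in\C$. Let $\cZ$ be the family of
spheres given by
\begin{equation}\label{Z}
\begin{gathered}
\Phi(C^{1/4}x)=\la C^{1/2}Rx,x\ra^2,\\
\la(a^2+C)^{1/2}Rx,x\ra=a\im z^2,\qquad \la Dx,x\ra=\re z^2 .
\end{gathered}
\end{equation}
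In Section~\ref{Examples} we show that the envelope of this family is, up to a
parallel transformation, a compact proper Dupin hypersurface $M(\Phi,D,R,a)$
with multiplicities $m,m',m,m'$. Our main result is the converse.

\begin{introtheorem}
Let $M$ be a compact connected proper Dupin hypersurface in $S^n$ with four
principal curvatures whose multiplicities are not all equal. Then $M$ is Lie
equivalent to some $M(\Phi,D,R,a)$.
\end{introtheorem}

\begin{introcorollary}
If $n\ne5,7,9,13$, every compact connected proper Dupin hypersurface in $S^n$
is isotopic, through such hypersurfaces, to an isoparametric hypersurface.
\end{introcorollary}

The proof of the theorem constructs $\Phi$ from $M$ without using the
isoparametric classification. It therefore covers the pairs
$(3,4),(4,5),(6,9)$ and $(7,8)$, which were the hardest in that
classification, together with all the others. We do not settle the four cases
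of equal multiplicities.

In Section~\ref{Lie} we collect the basic properties of the focal
submanifolds. In Section~\ref{Metric} we find a canonical metric on the pencil
of spheres tangent to $M$ at each point, and in Section~\ref{Quadric} we show
that it is induced by one quadratic form on the ambient space. In
Section~\ref{Point} we treat the case in which a focal submanifold of
multiplicity $m'$ consists of point spheres, by varying the ellipsoid that
contains it. In the remaining case, the linear flow of the quadratic form
singles out a timelike plane (Section~\ref{Plane}), and $\Phi$ is recovered
from a hyperplane section of a focal submanifold (Section~\ref{Compact}).

\section{Dupin hypersurfaces in Lie sphere geometry}\label{Lie}

We refer to \cite{Ce1} for background. Let $V=\R^{n+1}\oplus\C$ carry the form
$Q(x,z)=|x|^2-|z|^2$, with inner product $\la\,,\ra$. We identify a
self-adjoint operator $P$ with the form $P(w,w')=\la Pw,w'\ra$, and write
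$P(w)=P(w,w)$. Null lines are oriented spheres, those with $z$ real are the
point spheres, and $O(V)$ acts by Lie sphere transformations.

Let $k$ be a local lift of a spacelike submanifold of the Lie quadric. A
vector $\nu$ is \emph{normal} if it is orthogonal to $k$ and $dk$. Its shape
operator $A_\nu$ represents $\la\nu,d^2k\ra$ in the metric $\la dk,dk\ra$, so
that $A_k=-I$. The \emph{Legendre lift} consists of the null planes
$\spn\{k,\nu\}$ with $\nu$ normal. Its curvature spheres other than $[k]$ are
the $[\nu+\lambda k]$, where $\lambda$ is an eigenvalue of $A_\nu$.

Let $M$ be compact, connected and proper Dupin with $g=4$. It is real analytic
\cite{CCJ3}, so an analytic identity that holds on an open set holds on $M$.
Let $L\subset V$ be the bundle of null planes of its Legendre lift, and let
$K_1,\dots,K_4\subset L$ be the curvature spheres. We choose sections $k_i$ of
$K_i$, with $k_{i+4}=-k_i$, which follow one another around $L$ in this order.
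Let $T_i$ be the principal distributions and $S_i$ their leaves. The map
$\pi_i=\R^+k_i$ into the space $S^n\times S^1$ of null rays is constant on the
$S_i$. Its image $M_i$ is an immersed spacelike \emph{focal submanifold}, with
Legendre lift $M$.

The next lemma adapts the arguments of M\"unzner \cite{Mu} and Thorbergsson
\cite{Th}.

\begin{lemma}\label{top}
Suppose $m_1=m$ and $m_2=m'\ge2$.
\begin{enumerate}
\item[(a)] Each $M_i$ is embedded. The inner product is negative on pairs of
distinct points of $M_i$, and nonpositive on $M_i\times M_{i+1}$.
\item[(b)] $H^1(M_1;\R)=0$ and $H^m(M_2;\Z_2)\ne0$.
\item[(c)] Fix a leaf $S_2$, and let $\Gamma$ consist of the pairs $(p,p')$
with $p\in S_2$ and $p'\in S_1(p)$. The map $\pi_2(p')$ from $\Gamma$ to $M_2$
is an immersion at some point.
\item[(d)] No null vector has negative inner product with all points of
$M_{i-1}\cup M_{i+1}$.
\end{enumerate}
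\end{lemma}

\begin{proof}
The null segments from $k_i$ to $k_{i+1}$ map the double mapping cylinder of
the projections to the two leaf spaces into $S^n\times S^1$. Locally the image
is a null hypersurface, or the boundary of the future or past of a spacelike
submanifold. So it is locally the graph of a $1$-Lipschitz function over
$S^n$. The projection of the cylinder to $S^n$ is then a covering, hence a
homeomorphism, and the image is the graph of a $1$-Lipschitz function $t$ on
$S^n$. Two of its points have inner product $\cos d(x,x')-\cos(t-t')\le0$.
Equality means that $t$ changes at unit rate along a geodesic between them. At
a point of $M_{i+1}$, the function $t$ decreases at unit rate in more than one
direction, so it increases at unit rate in none. This proves (a).

With $\Z_2$ coefficients, the Mayer--Vietoris and Gysin sequences show that
\[
\pi_{1*}\pi_2^*:H^j(M_2)\to H^{j-m}(M_1),\qquad
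\pi_{2*}\pi_1^*:H^j(M_1)\to H^{j-m'}(M_2)
\]
are isomorphisms for $0<j<n-2$. This gives (b). Their composition on
$H^{m+m'}(M_2)$ is evaluation on $\Gamma$, which gives (c).

Suppose $w$ contradicts (d). Take an independent null vector $w'\perp w$, and
choose $\nu=w'+\kappa w$ so that $\la\nu,\cdot\ra$ has maximum $0$ on $M_i$. At
a maximum point, $\nu$ is a null normal with $A_\nu\le0$. Hence it is a
nonnegative combination of $k_{i-1}$ and $k_{i+1}$, contrary to
$\la w,\nu\ra=0$.
\end{proof}

\emph{From now on, except in Section~\ref{Examples}, we assume
$m_1=m<m'=m_2$.}

\begin{lemma}\label{N}
Along a leaf $S_i$, the lines $K_{i+2}$ sweep out the null cone of a
Lorentzian subspace $N_i\subset V$ of dimension $m_i+2$. The space of normal
vectors to $M_i$ is $K_i\oplus N_i$.
\end{lemma}

\begin{proof}
Fix a complement to $K_i$ in the normal space. For null $\xi$ in it, the
middle eigenvalue $\beta(\xi)$ of $A_\xi$ is the only one of multiplicity
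$m_i$. It is therefore a rational function on the complex null cone. It is
integral over the coordinate ring, which is normal, and it has degree one. So
$\beta$ is linear, and $N_i=\{\xi+\beta(\xi)k_i\}$.
\end{proof}

For null $\xi\in N_i$, the operator $A=A_\xi$ has eigenvalues $\lambda_0=0$ and
$\lambda_\pm=r\pm\sqrt q$. Thus
\begin{equation}\label{cubic}
A^3-2rA^2-\sigma A=0,\qquad q=\sigma+r^2 .
\end{equation}
Taking traces shows that $r$ is a linear form and $\sigma$ a quadratic form on
$N_i$. The latter is defined modulo $Q$ and is positive on the null cone.

There is one conformal structure on $L$ with $K_1\perp K_3$ and
$K_2\perp K_4$. Choose an analytic metric $h$ in it, and take the $k_i$ of
unit length. Then
\begin{equation}\label{h}
h(tk_i+\xi)=t^2+\sigma(\xi)\qquad(\xi\in K_{i+2}).
\end{equation}
Write $k_2=ck_1+sk_3$ and $k_4=-sk_1+ck_3$, where $c,s>0$. Put
$\ell_i=h(k_{i+2},\cdot)$ and $s_{ij}=\ell_i(k_j)$. At $\xi=k_{i+2}$ we have
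$2\sqrt q=1/(sc)$.

The Euclidean bundle $E=L^\perp/L$ is an orthogonal sum of subbundles $E_i$.
To $e\in E_i$ corresponds $\bar e\in T_i$, with
\begin{equation}\label{dk}
d_{\bar e}k\equiv\ell_i(k)\,e\pmod L
\end{equation}
for all sections $k$ of $L$. We represent $E_i$ by vectors of
$N_i\cap k_{i+2}^\perp$, and identify $TM_i$ with $\bigoplus_{j\ne i}E_j$. Let
$n_i\in N_i$ be a null vector with $\la n_i,k_{i+2}\ra=-1$. For a section $e'$
of $L^\perp$ we have $d_{\bar e}e'\equiv\la e,e'\ra n_i$ modulo $L^\perp$.

For distinct $i,j,l$, define a tensor $F$ by
\begin{equation}\label{F}
sc\,F(e_i,e_j,e_l)=s_{jl}\la d_{\bar e_i}e_j,e_l\ra .
\end{equation}
It is totally symmetric, since $d(dk_l)=0$. We write $F(e_i,e_j)$ for the
vector dual to $F(e_i,e_j,\cdot)$, and $F(e_i,e_j)_l$ for its component in
$E_l$. For $e\in E_i$, the shape operator $A_e$ of $M_i$ has diagonal blocks
$d\lambda_j(e)I$ and off-diagonal blocks $-sc\,F(e,\cdot,\cdot)/(s_{ij}s_{il})$.
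Let $e\perp n_i$ be a unit vector. Along the null curve
$k_{i+2}+te+t^2n_i/2$, perturbation theory gives
\begin{equation}\label{pert}
\lambda_j''=\la A_{n_i}X,X\ra
+2\sum_{l\ne j}\frac{|(A_eX)_l|^2}{\lambda_j-\lambda_l}
\end{equation}
for each unit eigenvector $X$ of $\lambda_j$. For $\lambda_\pm$ the sum is
$\pm sc\,|F(e,X)|^2$. Put
\[
\alpha_i(e)=q(e)-q(e,k_{i+2})^2/q(k_{i+2}).
\]
Then $(\sqrt q)''-2sc\,\alpha_i(e)$ does not depend on the unit vector $e$.
Using \eqref{pert} on both $M_i$ and $M_{i+1}$, we get for unit vectors
\begin{equation}\label{Gauss}
|F(e_i,e_{i+1})|^2=\alpha_i(e_i)+\alpha_{i+1}(e_{i+1})+c_i ,
\end{equation}
where $c_i$ depends only on the point of $M$.

We put $\cA=N_4\ni k_2$ and $\cB=N_2\ni k_4$. The letters $u$ and $v$ denote
vectors in $E_2$ and $E_4$.

\begin{lemma}\label{AB}
The spaces $\cA$ and $\cB$ are orthogonal, and $|F(u,v)_1|=|F(u,v)_3|$. On an
open dense set, $F(E_2,E_4)\ne0$.
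\end{lemma}

\begin{proof}
For the eigenvalue $0$ on $M_2$, equation \eqref{pert} says that
$\la A_{n_2}v,v\ra$ is a fixed nonzero multiple of
$|F(u,v)_1|^2-|F(u,v)_3|^2$, for every unit $u$. Since $m<m'$, either term can
be made zero by a choice of $u$. So both sides vanish, and
\begin{equation}\label{asymp}
\la A_\eta v,v\ra=0\qquad\text{for all }\eta\in\cB .
\end{equation}
The null cone of $\cA$ projects into $M_2$, and $\cA$ is spanned by the
$2$-jets of curves on that cone at $k_2$. Hence $\cA\perp\cB$.

Suppose that $F(E_2,E_4)$ vanishes identically. For each $e\in E_1$, the map
$F(e,\cdot):E_2\to E_3$ has a kernel. By \eqref{Gauss}, there is at every
point a unit $u$ with $F(E_1,u)=0$. The function
$\lambda_+(\xi)-\la A_\xi u,u\ra$ on the null cone of $N_1$ is nonnegative. By
\eqref{pert} its $2$-jet at $k_3$ is zero, hence so is its $3$-jet. Thus
$\lambda_+$ has third order contact with a linear form at every point of a
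nappe of the cone. That form has derivative zero, so $\lambda_+$ is linear
there, and $A_\xi u=\lambda_+(\xi)u$ along all of $S_1$. Consequently, at
every $(p,p')\in\Gamma$, there are nonzero vectors in $T_2(p)$ and $T_2(p')$
with the same image in $TM_1$. This contradicts Lemma~\ref{top}(c).
\end{proof}

Thus $V=\cA\oplus Z\oplus\cB$ orthogonally, where $Z\cong E_1\oplus E_3$. For
$X\in T_1+T_3$, the $Z$-components of $d_Xk_2$ and $d_Xk_4$ satisfy
\begin{equation}\label{Lambda}
(d_Xk_4)_Z=\Lambda(d_Xk_2)_Z,\qquad \Lambda|_{E_1}=c/s,\quad
\Lambda|_{E_3}=-s/c .
\end{equation}
From \eqref{dk} and \eqref{F} we also find
\begin{equation}\label{bracket}
[\bar u,\bar v]\equiv\overline{F(u,v)_1}-\overline{F(u,v)_3}
\pmod{T_2+T_4}.
\end{equation}

The next lemma also holds with the indices $2$ and $4$ interchanged.

\begin{lemma}\label{rank}
Let $\epsilon$ be the natural map to $V$ from the total space of the bundle
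$\cB$ over $M_2$. Its rank is at most $\dim\cB+2m$, with equality wherever
$A_\eta$ has rank $2m$. For all $\eta\in\cB$,
\begin{equation}\label{char}
\det(t-A_\eta)=t^{m'}\prod_{j=1}^m
\bigl(t^2-2r(\eta)t-\sigma(\eta)-s_jQ(\eta)\bigr).
\end{equation}
Here the $s_j$ are the eigenvalues of the form
$|F(e,u)|^2-\alpha_2(u)|e|^2$, with $|u|=1$, both on $E_1$ and on $E_3$.
\end{lemma}

\begin{proof}
Fix a point of $M_2$. For a tangent vector $X$, the class $\hat A_\eta X$ of
$d_X\eta$ modulo $\cB$ is bilinear in $(\eta,X)$, and it determines
$A_\eta X$. For null $\eta$ its kernel is $E_4$. The algebraic set
$J=\{\hat A_\eta X=0\}$ thus has a part $J_0$ of dimension $2m'+1$ over the
null cone.

Given $(\eta,v)\in J_0$, choose $u\ne0$ in $E_2$ with $F(u,v)=0$. Then
$d_{\bar v}u$ is orthogonal to $\cA$ and $Z$, so $(\eta+tu,v)\in J\setminus J_0$
for $t\ne0$. Therefore $J_0$ lies in the closure of $J\setminus J_0$, which
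has dimension at least $2m'+2$ near $J_0$. The fibers there have dimension at
most $m'$. So $\hat A_\eta$ has rank $2m$ on an open set, and rank at most
$2m$ everywhere.

Let $\lambda$ run over the $2m$ eigenvalues of $A_\eta$ that remain after
removing $m'$ zeros. Near a null vector, the numbers
$(\lambda^2-2r\lambda-\sigma)/Q$ are bounded, because eigenvalues are
Lipschitz. Their symmetric functions are then polynomials of degree zero. So
the eigenvalues are $r+\sqrt{q+s_jQ}$ and $r-\sqrt{q+s_j'Q}$, with constants
$s_j,s_j'$. Since $\tr A_\eta=2mr$, the two lists agree. Second order
perturbation along $k_4+tu$ identifies them.
\end{proof}

\section{Deformations of isoparametric hypersurfaces}\label{Examples}

Let $V'=\R^{n+1}\oplus\R$ be the span of the point spheres. The following
observation is due in substance to Pinkall and Thorbergsson \cite{PT}.

\begin{lemma}\label{ellipsoid}
Let $M$ be compact and proper Dupin with multiplicities $m,m',m,m'$. Suppose
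that $M_2\subset V'$, and that the vectors of $K_4$ along each leaf $S_2$ span
a complement to $K_2$ in the normal space. Let $Q'$ be a Lorentzian form on
$V'$ that vanishes on $M_2$. Then the Legendre lift of $M_2$, as a submanifold
of the sphere $Q'=0$, is proper Dupin with the same multiplicities.
\end{lemma}

\begin{proof}
The conormals of $M_2$ in $V'^*$ are the functionals $\la\eta+tk_2,\cdot\ra$,
$\eta\in N_2$. Their second fundamental forms have determinant proportional to
\begin{equation}\label{Theta}
t^{m'}\Theta^m,\qquad \Theta=t^2-2r(\eta)t-\sigma(\eta).
\end{equation}
The form $\Theta$ on the conormal space is Lorentzian, and the hyperplane
$t=0$ misses its null cone. The conormal $Q'(k_2,\cdot)$ has a definite second
fundamental form, so it lies inside the cone. Every pencil through it
therefore has three distinct degenerate members, with nullities $m,m',m$. They
are the curvature spheres other than $K_2$. They are the same hyperplanes as
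for $Q$, and each is tangent to $M_2$ along a submanifold whose dimension is
its nullity.
\end{proof}

Let $\Phi$ satisfy \eqref{CM}. We allow $m=0$, in which case
$\Phi=\la R_1x,x\ra^2$ for a traceless symmetric involution $R_1$. Let
$Y=\{\Phi=1\}\subset S^n$. By \cite{Mu}, the unit normals $\nu$ of $Y$ lie in
$Y$, and their shape operators have eigenvalues $1,0,-1$ with multiplicities
$m,m',m$. Moreover,
\[
\Phi(\alpha y+\beta\nu)=(\alpha^2-\beta^2)^2,\qquad
\nabla\Phi(\alpha y+\beta\nu)=4(\alpha^2-\beta^2)(\alpha y-\beta\nu).
\]
We need some consequences for $\cI_2(\Phi)$; compare Solomon \cite{So}. A
symmetric $X$ lies in $\cI_2$ if and only if $\la\nabla\Phi,Xx\ra=0$, that is,
$e^{tX}$ preserves $\Phi$. For $X\in\cI_2$, the vector $Xy$ is normal to $Y$
at $y$. So $X$ maps the cone over $Y$ into itself, and
\begin{equation}\label{Jordan}
XX'X\in\cI_2\quad\text{for }X,X'\in\cI_2,\qquad \tr X=-\tr A_{Xy}=0 .
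\end{equation}
The same holds for $\cI_1$, with $|x|^4-\Phi$ in place of $\Phi$. If
$R\in\cI_1$ and $D\in\cI_2$, then $\la Rx,Dx\ra$ vanishes on both focal
submanifolds, since one factor is normal and the other tangent to the focal
cone. Hence $RD=-DR$.

If also $R^2=I$, then
\begin{equation}\label{flat}
\Phi^\flat=\Phi-\la Rx,x\ra^2
\end{equation}
satisfies \eqref{CM} with multiplicities $(m-1,m'+1)$, and
$R,D\in\cI_2(\Phi^\flat)$. Conversely, let $\Phi^\flat$ be such a quartic, and
let $R,D\in\cI_2(\Phi^\flat)$ anticommute, with $R^2=I$. Then \eqref{flat}
defines a solution $\Phi$ of \eqref{CM} with $R\in\cI_1(\Phi)$ and
$D\in\cI_2(\Phi)$. Both statements follow at once from the criterion above.

\begin{theorem}\label{exist}
Let $m\ge1$ and $m'\ge2$, and let $D,R,a$ be as in \textup{(i)} and
\textup{(ii)}. The set $\cZ$ in \eqref{Z} is a compact spacelike submanifold
of the Lie quadric. Its two components have the same Legendre lift. After a
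parallel transformation, this is the lift of a compact connected proper Dupin
hypersurface $M(\Phi,D,R,a)\subset S^n$ with multiplicities $m,m',m,m'$.
\end{theorem}

\begin{proof}
First let $R=0$, and put $H=(I+D)^{1/2}$. Then $HY\subset S^n$, and its
Legendre lift is proper Dupin by Lemma~\ref{ellipsoid}. The curvature spheres
$K_2$ and $K_4$ have the form
\[
[Hy,1],\qquad [H^{-1}\nu,\,i|H^{-1}\nu|],\qquad y,\nu\in Y .
\]
The other two are the null $[x,z]$ for which $Hx=\nu\pm y$ and $\re z=\pm1$,
with $\nu$ a unit normal at $y$. They form the set
\begin{equation}\label{typeI}
\Phi(Hx)=0,\qquad 2(\re z)^2=|Hx|^2 .
\end{equation}
Now $C^{1/4}H^{-1}$ is the exponential of an odd function of $D$, so it
preserves $\Phi$. Hence \eqref{typeI} is $\cZ$. For $m=0$ it is still true
that $\cZ$ and $HY$ have the same Legendre lift, on which $K_2$ and $K_4$ have
multiplicity $m'$.

Now let $R^2=I$. Extend $C$ by zero on $\C$, and define
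\begin{equation}\label{P}
P_0(x,z)=\bigl((a^2+C)^{1/2}Rx,\;ia\bar z\bigr),\qquad P_1(x,z)=(Dx,\bar z).
\end{equation}
These operators anticommute, $P_0^2=a^2+C$, and $P_1^2=I-C$. By
\eqref{Jordan}, their products with functions of $C$ restrict to elements of
$\cI_2(\Phi^\flat)$. The set $\cZ$ is cut out by $Q=P_0=P_1=0$ on the cone
$\Phi^\flat(C^{1/4}x)=0$. That cone is smooth of codimension $m$ where
$x\ne0$, and $w,P_0w,P_1w$ are tangent to it at $w$. For $w\in\cZ$, the
vectors $P_0w,P_1w$ are orthogonal, with squares $C(w)>0$ and $-C(w)$. So
$\cZ$ is smooth and spacelike of codimension $m+2$. Its null normal directions
are
\[
tP_0w+P_1w+\eta,\qquad |\eta|^2=(1-t^2)C(w),
\]
with $\eta$ normal to the cone.

Fix $t$ with $|t|<1$, and put $K=(tP_0+P_1)/\sqrt{1+a^2t^2}$. Its restriction
$D_t$ to $\R^{n+1}$ has $I-D_t^2$ equal to a positive multiple of $C$. After a
rotation of $\C$, it acts on $\C$ by conjugation. So $\cZ$ is the hypersurface
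$P'=0$, where $P'=P_0+tP_1$, in the set $\cZ_t$ that belongs to
$(\Phi^\flat,D_t,0,0)$. Our normal is a null normal of $\cZ_t$. Let $L$ be the
corresponding plane.

We claim that the form $P'$ vanishes on the curvature spheres $K_2,K_4$ of
$\cZ_t$ in $L$. The operator $P'K+KP'$ is a scalar $2\alpha$. Write
$(I\pm D_t)^{1/2}=f\pm f'D_t$, where $f,f'$ are functions of $C$. On
$\R^{n+1}$,
\[
(f\pm f'D_t)(P'\mp\alpha)(f\pm f'D_t)
=f^2P'+f'^2D_tP'D_t-\alpha D_t .
\]
The right side and its product with $C^{-1}$ lie in $\cI_2(\Phi^\flat)$. Thus
the $x$-part of the form $P'$ equals $\alpha|x|^2$ on $K_2$ and $-\alpha|x|^2$
on $K_4$. The $z$-part has the opposite values, which proves the claim.

As $P'(w)=0$, the form $P'$ vanishes on $L$. So the second point of
$L\cap\cZ_t$ lies in $\cZ$, and it is a curvature sphere of the lift of $\cZ$
of multiplicity at least $m$. Restricting a shape operator to a hyperplane
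lowers its nullity by at most one, so $K_2$ and $K_4$ have multiplicity at
least $m'$ for $\cZ$. Together with $[w]$, this accounts for the whole
dimension.

On $K_2$ and $K_4$, the number $z^2$ is a positive and a negative multiple of
$1+iat$. On $\cZ$ it is never a real multiple of $1+iat$ with $|t|\le1$.
Otherwise $K(w)=0$ and $\|D_t\|\le1$ would give $Kw=\pm w$. So the four
curvature spheres remain distinct for $|t|=1$. The two that lie in $\cZ$ are
constant along their leaves, and so are the others, since $m'\ge2$. Choose the
point spheres to have $z^2\in\R^+(1+ia')$, with $a'$ slightly larger than $a$.
Then no curvature sphere is a point sphere, and we obtain an immersed
hypersurface. The same choice works for $R=0$. Finally, $\cZ$ varies smoothly
as $(D,a)$ is scaled to zero, where the statement about its components is
clear.
\end{proof}

\begin{remark}
For the Clifford quartic $\Phi=\sum_{i=0}^m\la R_ix,x\ra^2$ we may take
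$R=R_0$, and for $D$ any symmetric matrix of norm less than $1$ that
anticommutes with all $R_i$. The case $D=0$ is that of \cite{PT}. For
multiplicities $(4,5)$ and $(2,2)$, the manifold $Y$ consists of the
decomposable unit vectors in $\Lambda^2\C^5$ and $\Lambda^2\R^5$. There $D$
may be the real part of any small Pl\"ucker quadric. If $D\ne0$, then
$M(\Phi,D,0,0)$ is not Lie equivalent to an isoparametric hypersurface.
Indeed, the pencils in Lemma~\ref{ellipsoid} are all harmonic only if
$Q'(k_2,\cdot)$ is the pole of the hyperplane $t=0$, which means $Dy=0$.
\end{remark}

\section{A canonical metric on the pencil of tangent spheres}\label{Metric}

Define a $1$-form $\omega$ on $M$ by $d_Xk_i=\omega(X)k_i$ for $X\in T_i$.
Rescaling $h$ changes it by an exact form. Its closedness plays the role of
the equation $d\omega^0_0=0$ in \cite{CCJ2}.

\begin{proposition}\label{closed}
The metric $h$ can be chosen so that each $k_i$ is constant along $S_i$.
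\end{proposition}

\begin{proof}
It suffices to show that $d\omega=0$. For then, in a scale in which $k_1$ is
constant on its leaves, $\omega$ comes from $M_1$, and Lemma~\ref{top}(b)
applies.

Fix $i$. Normalize $k_i$ locally by a linear functional, and represent normal
vectors in the kernel of that functional. The shape operators become
$\tilde A_\xi=A_\xi+\beta(\xi)I$, with $\beta$ linear, and have eigenvalues
$\tilde\lambda_j=\lambda_j+\beta$. Let $\Pi_j$ be the eigenprojections, and
let $\nabla$ denote differentiation along $M_i$ with $\xi$ parallel. By the
Codazzi equation, $B=\nabla\tilde A$ is a symmetric cubic form, linear in
$\xi$. The Dupin condition says $\Pi_j\nabla\tilde\lambda_j=0$. By \eqref{h},
$\omega=-\frac12\la\gamma,dk_i\ra$, where
\begin{equation}\label{gamma}
\gamma=\sum_j\Pi_j\nabla\log(\sigma+\lambda_j^2)
=\sum_{j\ne l}\frac{\Pi_l\nabla\tilde\lambda_j}{\lambda_j-\lambda_l}.
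\end{equation}
This is a rational function of degree zero on the complex null cone of $N_i$.
It is constant exactly when $T_i$ lies in the kernel of $d\omega$.

Put $N=A^2-2rA=\sigma(I-\Pi_0)$. We claim that
\begin{gather}
(\sigma+A^2)\gamma,\qquad A(A-r)\gamma,\label{poly1}\\
\la NX,X\ra\la\gamma,X\ra+\la AX,X\ra\la A\gamma,X\ra\label{poly2}
\end{gather}
are polynomials in $\xi$, for each tangent vector $X$. The first is
$\nabla\sigma-2A\nabla\beta$. For the others, consider the polynomial
$B(AX,X,X)-\frac23rB(X,X,X)$. The terms involving three different eigenspaces
cancel, and it equals $\sum_j|\Pi_jX|^2\la b_j,X\ra$, where
\[
\Pi_jb_j=0,\qquad
\Pi_lb_j=(\lambda_j-\lambda_{l'})\Pi_l\nabla\tilde\lambda_j
\quad\text{for }\{j,l,l'\}=\{0,+,-\}.
\]
Interpolation gives $b_j=b_0+\lambda_jb'+\lambda_j^2\gamma$, with
\[
b_0=(A-2r)\nabla\beta,\qquad b'=\nabla(3\beta+2r)+(A-2r)\gamma .
\]
Substituting proves the claim for \eqref{poly2}, and $\sum\Pi_jb_j=0$ proves
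it for $A(A-r)\gamma$.

The poles of $\gamma$ lie in $\sigma q=0$, which has no real points. We shall
use the fact that a real divisor without real points on the projective quadric
of $N_i$ is cut out by a real form.

\emph{The cases $i=2,4$.} Take $i=2$. At a general point, fix $v$ with
$F(E_2,v)\ne0$, and put $\phi(\xi)=|A_\xi v|^2$. Let $\gamma_0\ne0$ be the
leading coefficient of $\gamma$ along a component of its polar divisor. On
that component, \eqref{poly2} vanishes with $\gamma_0$ in place of $\gamma$.
Suppose $\phi\ne0$ there. Evaluate this cubic and its gradient at $X=v$, using
\eqref{asymp}. We get
\[
\la\gamma_0,v\ra=0,\qquad \phi\gamma_0+2\la\gamma_0,Av\ra Av=0 .
\]
Pairing with $Av$ leads to $\gamma_0=0$. So the real form that defines the
reduced polar divisor divides $\phi$. The quotient has degree at most one and
vanishes to second order at $k_4$, so it is a multiple of $\la k_4,\cdot\ra$.
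Hence $|A_uv|^2$ is a multiple of $|u|^2$. But $u\mapsto F(u,v)$ is nonzero
and has a kernel. Therefore $\gamma$ has no poles and is constant.

\emph{The case $i=1$.} The kernel of $d\omega$ contains $T_2+T_4$. So
$A\,d\gamma=0$, where $d$ is taken along the cone. Let $W$ be the common
kernel of all $A_\xi$. We show first that $d\gamma$ takes values in $W$, at
general points of $M_1$. This is clear if $\Pi_0$ or $\gamma$ is constant on
the cone, so assume that neither is.

At a pole, $A\gamma_0=0$. Then $N=0$ there by \eqref{poly2}, and $\sigma=0$ by
taking the trace. Since $N/\sigma$ is not constant, the common divisor of the
entries of $N$ is a real hyperplane section $\tau=0$, where
$\sigma=\tau\tau'$. The pole along it is simple, as we see in three cases.

If $r$ is not a multiple of $\tau$, then $A-r$ is invertible at general points
of the divisor. So $A\gamma$ is regular by \eqref{poly1}, and then
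$\tau\gamma$ is regular by \eqref{poly2}. If $r=\kappa\tau$, then
\eqref{poly1} shows that $\tau(\tau'+\kappa A)\gamma$ is regular, and $A$ is
nilpotent on the divisor. This suffices unless $\tau'$ is a multiple of
$\tau$. In that last case, the $\lambda_j$ are multiples of $\tau$ and the
$\tau\Pi_j$ are linear, so we can use the first formula in \eqref{gamma}.

Identify the real cone, cut by $\tau=1$, with the unit sphere in $\R^{m+1}$.
On it $\gamma=\gamma^0+\gamma^1(\xi)$, $A=A^0+A^1(\xi)$ and $r=r^0+r^1(\xi)$
are affine functions. From $A\,d\gamma=0$ we get
\[
A^0\gamma^1(e)=0,\qquad A^1(\xi)\gamma^1(e)=\la\xi,e\ra x_0
\]
for a fixed vector $x_0$. The vanishing of $N$ on $\tau=0$ gives
$A^1(\xi)x_0=2r^1(\xi)x_0$. For orthonormal $e,e'$,
\[
\la\gamma^1(e),x_0\ra=\la A^1(e')\gamma^1(e),\gamma^1(e')\ra=0,\qquad
|x_0|^2=\la\gamma^1(e),A^1(e)x_0\ra=0 .
\]
So $\gamma^1$ takes values in $W$, as claimed.

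Now let $w$ be a local section of $W$, and let $G$ be the compression of
$X\mapsto\nabla_Xw$ to $W^\perp$. The Codazzi equation gives
$\nabla_w\tilde A=-AG$ as forms on $W^\perp$. So $AG$ is symmetric, and $G$
preserves $\ker A\cap W^\perp$. By \eqref{gamma}, $-m'\la\gamma,w\ra$ is the
trace of $G$ on the quotient by this subspace. It is a sum of eigenvalues of
$G$, which does not depend on $\xi$. Hence $\la\gamma,w\ra$ is constant on the
cone, and $d\gamma=0$.

Finally, $d\omega$ vanishes on $T_3\times T_3$, because $\omega$ is exact on
each leaf.
\end{proof}

We use this metric from now on. It is unique up to a constant factor.

\section{A sufficient condition to be a quadric}\label{Quadric}

\begin{definition}
An analytic field $p$ of quadratic forms on $L$ is \emph{regular} if, along
every leaf $S_i$, it is the restriction of a fixed quadratic form on
$K_i\oplus N_i$.
\end{definition}

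\begin{theorem}\label{extension}
A regular field $p$ is the restriction of a constant quadratic form on $V$,
which is unique modulo $Q$.
\end{theorem}

\begin{proof}
For uniqueness, let $P$ vanish on every $L$. Differentiating gives
$PL\subset L$. Differentiating again and using \eqref{dk}, we find that $P$
preserves each $K_i$. So $P=\kappa I$ on $L$, for a constant $\kappa$. Then
$P=\kappa I$ on the spaces $L^\perp=L+dL$, and these span $V$.

It suffices to prove existence locally. Extend $p$ to a field $P$ of quadratic
forms on $V$, and let $\eta=dP$. Give $L$, $L^\perp$ and $V$ the weights $0,1$
and $2$. The weight of a component of a bilinear form is the sum of the
weights of its arguments. We remove the components of $\eta$ of weight $j$ by
changing $P$ in weight $j+1$, for $j=0,1,\dots$. We use the equation
$d\eta(X,Y)=0$, together with
\[
(d_X\eta_Y)(w,w')=d_X(\eta_Y(w,w'))-\eta_Y(d_Xw,w')-\eta_Y(w,d_Xw').
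\]
Along $S_i$, let $\Delta$ be the difference between $P$ and the fixed form on
$K_i\oplus N_i$. On that space, $\eta_X=d_X\Delta$ for $X\in T_i$.

\emph{Weight $0$.} For $X\in T_i$ we have $\eta_X(k_i,k_i)=0$, so $\ell_i$
divides $\eta_X|_L$. By \eqref{dk}, a change of $P$ on $L\times E_i$ removes
this component. Then $\Delta(L,E_i)=0$.

\emph{Weight $1$.} For $e\in E_i$, $e'\in E_j$ and $k\in L$, closedness gives
\[
\ell_i(k)\eta_{\bar e'}(k,e)=\ell_j(k)\eta_{\bar e}(k,e').
\]
If $i=j$, we also have $\eta_{\bar e}(k_i,e')=-\la e,e'\ra\Delta(k_i,n_i)$. A
change of $P$ on $E\times E$ therefore makes
$\eta_{\bar e}(k,e')=\la e,e'\ra\phi_i(k)$, where $\phi_i\in L^*$ can be
altered by multiples of $\ell_i$. A change on $L\times V/L^\perp$ alters the
numbers $\phi_i(k_i)$ by the values at the $k_i$ of an arbitrary quadratic
form. So we may assume
\[
\phi_1=\varepsilon\ell_2,\qquad\phi_2=\phi_3=\phi_4=0 .
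\]
We must show that $\varepsilon=0$.

Let $e\in E_1$. Evaluating $d\eta(\bar u,\bar v)$ on $(k,e)$, and
$d\eta(\bar e,\bar u)$ on $(k,v)$, we obtain from \eqref{F} and
\eqref{bracket}
\begin{equation}\label{three}
\eta_{\bar u}(v,e)=0,\quad \eta_{\bar v}(u,e)=-\varepsilon F(e,u,v),\quad
\eta_{\bar e}(u,v)=\varepsilon sF(e,u,v).
\end{equation}
For $e\in E_3$ all three vanish. Evaluating $d\eta(\bar u,\bar v)$ on
$(k_4,v')$ gives $\eta_{\bar v}(u,v')=\la v,v'\ra\eta_{\bar u}(k_4,n_4)$. We
make this zero by a change of the weight $3$ component $P(u,n_4)$. Likewise we
make $\eta_{\bar u}(u',v)=0$.

Now evaluate $d\eta(\bar u,\bar v)$ on $(u,v)$. By Lemma~\ref{AB},
$d_{\bar u}v$ lies in $Z\oplus(\cA\cap k_2^\perp)$, and its $E_1$-component is
$-sF(u,v)_1$. Similarly $d_{\bar v}u\in Z\oplus(\cB\cap k_4^\perp)$. By
\eqref{three}, each of the terms $-\eta_{\bar v}(u,d_{\bar u}v)$ and
$-\eta_{[\bar u,\bar v]}(u,v)$ equals $-\varepsilon s|F(u,v)_1|^2$. The result
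is
\begin{equation}\label{eps}
2\varepsilon s\,|F(u,v)_1|^2
=|v|^2\eta_{\bar u}(u,n_4)-|u|^2\eta_{\bar v}(n_2,v).
\end{equation}
On unit vectors, the right side is a function of $u$ plus a function of $v$.
The left side does not change sign. It has a zero for each fixed $u$ and for
each fixed $v$, because $m<m'$. So both sides vanish identically, and
$\varepsilon=0$ by Lemma~\ref{AB}.

\emph{Weight $2$.} From here on we work modulo $Q$. The vanishing in weight
$1$ says that $\Delta(k_i,\cdot)=0$, and that modulo $Q$ the form $\Delta$
vanishes on $K_{i+2}\times N_i$ and on $E_i\times E_i$. Hence, for
$e,e',e''\in E_i$, we have $\eta_{\bar e}(k_i,n_i)=0$, and
$\eta_{\bar e}(e',e'')$ is a sum of terms each containing an inner product of
two of the three vectors.

The first fact allows us to remove $\eta$ on $L\times V$, by a change of
weight $3$ and a multiple of $Q$. Closedness then says that
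$\ell_i(k)\eta_{\bar e'}(e,\cdot)=\ell_j(k)\eta_{\bar e}(e',\cdot)$ on $E$, for
$e\in E_i$ and $e'\in E_j$. So the only components left in weight $2$ are
\[
\eta_{\bar e}(e',e'')=\la e,e'\ra\la\rho_i,e''\ra+\la e,e''\ra\la\rho_i,e'\ra
+\la e',e''\ra\la\rho_i,e\ra ,
\]
where $e,e',e''$ and $\rho_i$ lie in one $E_i$.

Let $i,j,l$ be distinct, and evaluate $d\eta(\bar e,\bar e_j)$ on $(e',e_l)$,
with $e,e'\in E_i$. This gives
\begin{equation}\label{rho}
\eta_{\bar e}(e',f)=\la e,e'\ra\,\eta_{\bar e_j}(n_i,e_l),
\end{equation}
where $f$ is a nonzero multiple of $F(e_j,e_l)_i$. By Lemma~\ref{AB} we can
arrange $f\ne0$. The symmetric product of $\rho_i$ and $f$ is a multiple of
the metric. Since $m'\ge2$, we get $\rho_2=\rho_4=0$.

Next evaluate $d\eta(\bar e,\bar u)$ on $(e,v)$, first for $e\in E_2$
orthogonal to $u$ and then for $e\in E_4$ orthogonal to $v$. We get
$\eta_{\bar u}(n_2,v)=\eta_{\bar u}(n_4,v)=0$. Any two of the $n_i$ span
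$V/L^\perp$, so $\eta_{\bar u}(\cdot,v)=0$. Then \eqref{rho} gives
$\rho_1=\rho_3=0$.

\emph{Weights $3$ and $4$.} Evaluate $d\eta(\bar e,\bar e_j)$ on $(e,e_l)$,
with $e\in E_i$ and $i\ne j,l$. If $e_j\perp e_l$, we get
$\eta_{\bar e_j}(n_i,e_l)=0$ for at least two values of $i$. So
$\eta_{\bar e_j}(e_l,\cdot)=\la e_j,e_l\ra\psi_j$ with
$\psi_j\in(V/L^\perp)^*$. Taking $e_l=e_j$ gives $\psi_j(n_i)=\psi_i(n_j)$.
Thus $\psi_j=\Psi(n_j,\cdot)$ for the symmetric form $\Psi$ determined by
$\psi_1$ and $\psi_2$, and a change of weight $4$ removes these components.
Finally, closedness gives $\eta_{\bar e_j}(n_i,\cdot)=0$ for $i\ne j$. So $P$
is constant modulo $Q$.
\end{proof}

By \eqref{h}, the metric $h$ is regular. \emph{We denote by $C$ a quadratic
form on $V$ that induces it.} In particular $C(k_2,\cB)=C(k_4,\cA)=0$.

We shall also use the field $p_0$ that vanishes on $K_1$ and $K_3$ and has
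$p_0(k_2)=1$. It satisfies $p_0(k_4)=-1$, and for $\xi\in\R^+k_{i+2}$,
\begin{equation}\label{p0}
p_0(tk_i+\xi)=\begin{cases}
2t\sqrt{q(\xi)},&i=1,\\ t^2-2tr(\xi)-\sigma(\xi),&i=2 .\end{cases}
\end{equation}
For $i=3,4$ the signs are reversed.

\section{One focal submanifold consists of point spheres}\label{Point}

\begin{theorem}\label{caseA}
If $M_2$ or $M_4$ is orthogonal to a timelike vector, then $M$ is Lie
equivalent to some $M(\Phi,D,0,0)$.
\end{theorem}

\begin{proof}
After relabeling and a Lie sphere transformation, $M_2\subset V'$. On $N_1$
and $N_3$, the eigenvalue belonging to $K_2$ is then linear, and so is
$\sqrt q$. By \eqref{p0}, the field $p_0$ is regular. Let $P$ extend it. The
form $X=C-P$ vanishes on $M_2$, and
\begin{equation}\label{Xr}
X(k_2,\eta)=r(\eta)\qquad(\eta\in\cB).
\end{equation}

\emph{Step 1: we can change the sphere containing $M_2$ so that $r=0$.}
Regard $M_2$ as a submanifold of $S^n\times\{1\}$. It spans $V'$, because the
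form $\Theta$ in \eqref{Theta} is nondegenerate. Call a conormal at $y$
\emph{interior} if it lies in the same component of $\{\Theta>0\}$ as
$\la y,\cdot\ra$. The boundary of this cone consists of the functionals defined
by $\R^+k_1$ and $\R^+k_3$. By Lemma~\ref{top}(a), an interior conormal at $y$
is negative on $M_2\setminus\{y\}$.

Let $\mathcal D$ be the set of quadratic forms $Q'$ on $V'$ that vanish on
$M_2$ and for which every $Q'(y,\cdot)$ is interior. It is an open cone in the
space of forms vanishing on $M_2$, and it contains $Q$.

We claim that a member $Q'$ of $\mathcal D$ of index at most one is
Lorentzian. Let its kernel have dimension $j>0$. Projection along the kernel
embeds $M_2$ in a sphere $S^{n-j}$. The new conormal spaces are subspaces of
the old ones that contain interior vectors. As in Lemma~\ref{ellipsoid}, if
$j<m'$, a small tube is proper Dupin with multiplicities $m'-j,m,m',m$. If
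$j=m'$, then $M_2$ is a proper Dupin hypersurface with multiplicities
$m,m',m$. Both contradict \cite{Th}. If $j=m'+1$, then $M_2$ is a sphere,
contrary to Lemma~\ref{top}(b). This proves the claim.

On the Lorentzian members of $\mathcal D$, minimize the scale invariant
function
\[
J(Q')=\int_{M_2}f^{-2n}\,dy,\qquad f(y)=(\Theta/t^2)\bigl(Q'(y,\cdot)\bigr).
\]
Let $Q'\ne0$ be a limit of a normalized minimizing sequence. Where
$Q'(y,\cdot)\ne0$, this conormal is interior. Otherwise the smooth function
$f$ would have a zero, and $J$ would tend to infinity by Fatou's lemma. Such
a point $y$ exists, and then $Q'(y,y')<0$ for all $y'\ne y$. So no
$Q'(y',\cdot)$ is zero. Hence $Q'\in\mathcal D$, and by the claim it is
Lorentzian and minimizes $J$.

By Lemma~\ref{ellipsoid}, $Q'$ defines a compact proper Dupin hypersurface
$M'$ with the same multiplicities. From now on, all notation refers to $M'$.
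This changes $f$ only by a fixed positive function of $y$. By \eqref{Xr}, the
derivative of $\log f(y)$ in the direction $X$ is a negative multiple of
$|r|^2$, where $r$ is viewed on the Euclidean normal space of $M_2$ in the
sphere $Q'=0$. Since $Q'$ is a critical point, $r=0$ on $N_2$. So $c=s$, and
$r=0$ on $N_4$ too.

\emph{Step 2: $M'$ is isoparametric.} The vector $Xk_2$ is normal to $M_2$,
and orthogonal to $\cB$ by \eqref{Xr}. So $Xk_2=\kappa k_2$, with $\kappa$
constant. The image $U$ of $X-\kappa$ is orthogonal to $M_2$. It therefore
consists of vectors of $\cB$ with zero shape operator. It contains no null
vector, and by Lemma~\ref{AB} it has codimension at least two in $\cB$. The
form $X-\kappa Q$ is positive on the null cone of $\cB$ and vanishes on
$U^\perp$. So $\cB\cap U^\perp$ is spacelike, and $U$ is a timelike line.

Thus $h-p_0=\la w,\cdot\ra^2$ on $L$, for a constant timelike $w\in\cB$. In
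the same way, $h+p_0=\la w',\cdot\ra^2$ for a constant timelike $w'\in\cA$.
Each $K_i$ is orthogonal to a fixed vector in the negative definite plane
$\spn\{w,w'\}$. Take this plane as the factor $\C$. Then the principal
curvatures are constant, and $M_2$ is the focal submanifold $Y$ of a quartic
$\Phi$.

The original form $Q|_{V'}$ vanishes on $Y=-Y$, and it is negative on pairs of
distinct points. So it is a positive multiple of $\la(I+D)x,x\ra-z^2$, with
$D\in\cI_2(\Phi)$ and $I+D>0$. By \eqref{Jordan} the odd powers of $D$ are
traceless, so $\|D\|<1$. Hence the original $M_2$ is M\"obius equivalent to
$(I+D)^{1/2}Y$.
\end{proof}

\section{A canonical timelike plane}\label{Plane}

\begin{proposition}\label{plane}
Suppose that neither $M_2$ nor $M_4$ is orthogonal to a timelike vector. After
adding a multiple of $Q$ to $C$ and applying a Lie sphere transformation, the
operator $C$ is zero on $\C$ and positive definite on $\R^{n+1}$. The function
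$\theta=\arg z(k_2)$ is constant along $T_2$ and $T_4$, and
$z(k_4)\perp z(k_2)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the flow of $C$.} By Lemma~\ref{rank}, near their null cones the
spaces $\cA$ sweep out a submanifold $\mathcal Y\subset V$. It contains the
cone over $M_2$ as a hypersurface, and its normal space at $k_2$ is $\cB$. At
a nearby point $w$, the normal space of $\mathcal Y$ contains the points of
$M_4$ whose space $\cA$ passes through $w$. By continuity it is spanned by
them. Since $C(\cA,k_4)=0$, the vector field $w\mapsto Cw$ is tangent to
$\mathcal Y$. It is transverse to the null cone, since $C(k_2)=1$.

So near the cone over $M_2$, the manifold $\mathcal Y$ is the flow-out of that
cone under $e^{tC}$. For small $t>0$, the vector $e^{-tC}k_2$ is timelike and
lies in some $\cA$, inside the nappe that belongs to $M_2$. Let $\cK_2$ be the
closed convex cone generated by $M_2$. By compactness,
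$e^{-tC}\cK_2\subset\cK_2$ for all $t\ge0$. The same statements hold for $M_4$
and its cone $\cK_4$.

\emph{Step 2: the lowest eigenspace.} By Lemma~\ref{top}(a), every nonzero
vector of $\cK_2$ is timelike or lies on a ray of $M_2$. Since $C>0$ on $M_2$,
an eigenvector in $\cK_2$ must be timelike.

The set $M_2\cup M_4$ spans $V$. By the Perron--Frobenius theorem for
invariant cones \cite{Bi}, the smallest real part of an eigenvalue of $C$ is
itself an eigenvalue. Normalize it to be $0$. Let $\Pi$ be the leading Laurent
coefficient at $\kappa=0$ of $(C+\kappa)^{-1}=\int_0^\infty e^{-t(C+\kappa)}dt$.
It maps $\cK_2$ and $\cK_4$ into themselves, so its image contains a timelike
vector. Hence $\Pi^2\ne0$. The pole is therefore simple, and $\Pi$ is the
orthogonal projection onto the nondegenerate space $V_0=\ker C$.

By hypothesis, $\Pi M_2$ and $\Pi M_4$ are not zero. A timelike vector in
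$\Pi\cK_2$ has negative inner product with all of $M_2$. So $\Pi M_2$ consists
of timelike vectors, and so does $\Pi M_4$.

Suppose $V_0$ has index one. If $\dim V_0\ge2$, some null vector of $V_0$ is
negative on $M_2$ and on one of $\pm M_4$, contrary to Lemma~\ref{top}(d). If
$\dim V_0=1$, then $\cK_2$ meets $\pm\cK_4$. By Lemma~\ref{top}(a), a common
vector is orthogonal to $M_1$ or to $M_3$, and then so is some point of $M_2$.
This is impossible, since a null normal has nonzero shape operator. So $V_0$
has index two, and $C$ is positive definite on the Euclidean space
$V_0^\perp$.

\emph{Step 3: $\Pi\cA$ and $\Pi\cB$ are lines.} Let $G$ be the set of
$w\notin V_0$ with $\Pi w$ timelike. The orbit $e^{tC}w$ of such a vector
crosses the null cone once, transversally. The crossing point is an analytic
function of $w$. By Step 1 it lies in the cone over $M_2$ for $w\in\cA$ near
$k_2$. This therefore holds on the whole component of $\cA\cap G$ containing
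$k_2$, and $\Pi$ maps that component into $\Pi\cK_2$.

The space $\cA\cap V_0$ has no null vector. So it contains at most one
timelike line, whose removal disconnects nothing. Hence a whole component of
the set of timelike vectors of $\Pi\cA$ lies in $\Pi\cK_2$. If
$\dim\Pi\cA\ge2$, such a component has a nonzero null vector in its closure or
contains a pair $\pm w$. Both are impossible in $\Pi\cK_2$.

Choose any negative definite plane in $V_0$ as the factor $\C$. We have shown
that $\arg z(k_2)$ and $\arg z(k_4)$ are constant along $T_2+T_4$.

\emph{Step 4: there is a point at which no unit vectors $e_i\in E_i$ satisfy
$F(e_i,e_{i+1})=0$ for all $i$.} Represent $E$ by $(L+CL)^\perp$, which
contains $dk_{i+2}(T_i)$. Move along $S_i$ so that $k_{i+2}$ has velocity
$e_i$ and acceleration $a_i\perp E_i$. A subscript $i$ on a function denotes
the derivative along this curve. Put $c/s=e^\psi$.

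The curve $k_3+e^\psi k_1$ along $S_1$ consists of normals to $M_1$. The curve
$-k_4+e^\psi k_2$ along $S_2$ lies in the cone over $M_1$. The inner product
of their accelerations is computed by \eqref{pert}, which gives
\[
2s^2c\,|F(e_1,e_2)|^2=\la a_1,a_2\ra+c(\psi_{11}+\psi_1^2+\psi_{22}+\psi_2^2).
\]
Shifting the indices by one interchanges $s$ and $c$ and reverses the sign of
$\psi$.

We have $\la a_i,k\ra=-h(k_{i+2},k)$ and $C(a_i,k)=-C(e_i)h(k_{i+2},k)$ for
$k\in L$. Hence $a_i=-Ck_{i+2}+a_i'+a_i''$, where $a_i'\in E_{i-1}+E_{i+1}$,
$a_i''\in L$, and
\begin{equation}\label{acc}
h(a_i'',k)=C^2(k_{i+2},k)-C(e_i)h(k_{i+2},k).
\end{equation}
So $\la a_1,a_2\ra=c\,(C(e_1)+C(e_2))-C^2(k_3,k_4)$. Add the four equations,
with weights $s,c,s,c$. The second derivatives of $\psi$ cancel, leaving
\begin{multline}\label{sum}
s^2\bigl(|F(e_1,e_2)|^2+|F(e_3,e_4)|^2\bigr)
+c^2\bigl(|F(e_2,e_3)|^2+|F(e_4,e_1)|^2\bigr)\\
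=\sum_i\bigl(C(e_i)+\psi_i^2\bigr)-C^2(k_1)-C^2(k_3).
\end{multline}

Take a maximum point of the area
$|z(k_1)\wedge z(k_3)|=|z(k_2)\wedge z(k_4)|$. By Step 3, the vanishing of the
first derivatives gives $z(E_2+E_4)=0$ there. Also $z(Ck)=0$. So
$z(a_i)=z(a_i'')$ for $i=1,3$. By \eqref{acc}, the conditions on the second
derivatives are $C(e_1)\ge C^2(k_3)$ and $C(e_3)\ge C^2(k_1)$. Moreover
$\Pi e_2=0$, so $C(e_2)>0$. The right side of \eqref{sum} is therefore
positive.

\emph{Step 5: $z(k_2)\perp z(k_4)$.} Let $\cB_0=\cB\cap\ker z$, a hyperplane
in $\cB$. Suppose that $A_{\eta_0}$ has rank $2m$ for some $\eta_0\in\cB_0$.
Let $U(\eta)$ be the orthogonal complement of the image of $d\epsilon$ at
$\eta$. It contains $k_2$, and by Lemma~\ref{rank} it varies continuously near
$\eta_0$.

By Step 3, on one side of $\cB_0$ the map $\epsilon$ takes values in the
flow-out of the cone over $M_4$. There $U(\eta)$ has the form $e^{tC}\cA$, for
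the space $\cA$ at some point of $M$. So $z(U(\eta))=\R z(k_2)$, and this
persists at $\eta_0$. On the other hand, $\arg z(k_4)$ is a function on $M_2$,
and the vector $iz(k_4)/|z(k_4)|\in\C$ is orthogonal to $\cB$. Differentiating
this relation at $\eta_0$ shows that the vector lies in $U(\eta_0)$. Hence
$z(k_2)\perp z(k_4)$.

Suppose the assertion is false, and $m\ge2$. Then at a general point $A_\eta$
has rank less than $2m$ on all of $\cB_0$. By \eqref{char}, some
$\sigma+s_jQ$ is a product $\tau\tau'$ of linear forms. Since $m'\ge3$, there
is a unit $u\in\cB\cap k_4^\perp$ with $\tau(u)=\tau'(u)=r(u)=0$. It satisfies
$\alpha_2(u)+s_j=0$. By Lemma~\ref{rank}, there are unit vectors $e_1,e_3$
with $F(e_1,u)=F(e_3,u)=0$. The same argument applies to $M_4$, and by
\eqref{Gauss} we can use the same $e_1$ and $e_3$. The existence of such
vectors is a closed condition, so this contradicts Step 4.

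If $m=1$, argue directly. The vectors $iz(k_2)$ and $iz(k_4)$ lie in
$Z\oplus\cB$ and $\cA\oplus Z$. Let $f$ and $f'$ be their $Z$-components.
Choose $u,v$ with $w=(d_{[\bar u,\bar v]}k_2)_Z\ne0$. By \eqref{bracket} and
Lemma~\ref{AB}, $w\perp\Lambda w$. Step 3 gives $f\perp w$ and
$f'\perp\Lambda w$. As $\dim Z=2$, we get $f\perp f'$, which is the assertion.

Finally, the assertion holds for every negative definite plane in $V_0$. If
$\dim V_0\ge3$, the corresponding forms $|z|^2$ span all quadratic forms on
$V_0$, so they cannot all vanish on the pair $(\Pi k_2,\Pi k_4)$. Hence
$V_0=\C$.
\end{proof}

\section{Compact proper Dupin hypersurfaces}\label{Compact}

We keep the hypothesis and the normalization of Proposition~\ref{plane}. Then
$\theta$ is not constant. Define $f\in Z$ by $d\theta=\la f,dk_2\ra$. By
\eqref{Lambda}, the $Z$-components of $z(k_4)$ and $z(k_2)$ are nonzero
multiples of $f$ and $\Lambda^{-1}f$. Since $z(k_4)\perp\cA$ and
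$z(k_2)\perp\cB$, we get
\begin{equation}\label{iso}
z(k_4)\in\cB+\R f,\qquad\la f,\Lambda^{-1}f\ra=0,\qquad|\Lambda^{-1}f|=|f|.
\end{equation}

\begin{lemma}\label{Clifford}
After scaling $h$ and rotating $\C$, there are anticommuting symmetric
matrices $R,D$, with $R^2=I$ and $I-D^2=C$, and a number $a>0$, such that the
forms $P_0,P_1$ in \eqref{P} vanish on $M_1\cup M_3$. Where $\theta=0$, their
restrictions to $L$ are $0$ and $-p_0$.
\end{lemma}

\begin{proof}
Put $\chi=e^{2i\theta}$. For $\xi\in\R^+k_3$ write $\xi'=\xi+r(\xi)k_1$. The
vectors $\xi'\pm\sqrt q\,k_1$ span $K_2$ and $K_4$. Their $z$-components are
orthogonal, so
\begin{equation}\label{chi}
\chi\sqrt{q(\xi)}=z(\xi')z(k_1)/|z(k_1)|^2 .
\end{equation}
This is linear in $\xi$, and the same holds on $N_3$. By \eqref{p0}, the field
$\re(\bar\zeta\chi)\,p_0$ is regular for every $\zeta\in\C$. Extend it to a
form $P_\zeta$ that depends real linearly on $\zeta$.

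At a given point take $\zeta=i\chi$. Then $P_\zeta k_2\equiv f$ modulo $k_2$,
and $P_\zeta k_4\equiv-\Lambda^{-1}f$ modulo $k_4$. By \eqref{iso},
\begin{equation}\label{square}
P_{i\chi}^2\big|_L=|f|^2h .
\end{equation}

We claim that the quadratic forms $\zeta\mapsto P_\zeta^2(k_1)$ and
$\zeta\mapsto P_\zeta^2(k_3)$ equal one constant form $b(\zeta)$. Work near a
point where $f\ne0$. The function $|f|^2$ is constant along $T_2$ and $T_4$.
By \eqref{square}, it is a function of $\theta$ along each $S_1$ and $S_3$. So
$d|f|^2=\kappa_i\,d\theta$ on $T_i$, for $i=1,3$.

Let $f_1\ne0$ be the $E_1$-component of $f$. Then $F(f_1,u,v)\ne0$ for some
$u,v$. For $m=1$ this is Lemma~\ref{AB}. For $m\ge2$, define $q$ by
\eqref{chi}. Then $\alpha_1$ is nonnegative with kernel $f_1^\perp\ne0$. By
\eqref{Gauss}, $F(f_1,\cdot)$ is injective on $E_2$, so its image is not
contained in $E_3$.

Both $d\theta$ and $d|f|^2$ annihilate the bracket \eqref{bracket}. Hence
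$\kappa_1=\kappa_3$, and $|f|^2$ is locally a function of $\theta$. With
\eqref{square}, this proves the claim. The form $b$ is Lorentzian. Indeed, it
is the Gram form of the real and imaginary parts of \eqref{chi}, which are
independent and have a spacelike common kernel.

The form $P_\zeta^2-b(\zeta)C$ vanishes on $K_1$ and $K_3$, so on $L$ it is a
multiple of $p_0$. By \eqref{square}, the factor is
$\re(\bar\zeta\chi)\lambda(\zeta)$, where $\lambda$ is linear in $\zeta$.
Evaluating on $k_2$ and $k_4$ shows that $\lambda$ is constant along $T_2$ and
$T_4$. Along $S_1$, the function $\re(\bar\zeta\chi\sqrt q)\lambda(\zeta)$ is
linear for every $\zeta$. The linear forms $\re(\bar\zeta\chi\sqrt q)$ have no
common divisor on the complex null cone. So $\lambda$ has no poles and is
constant along $S_1$. The same holds along $S_3$.

Thus $\lambda$ is constant on $M$. Subtract $\frac12\lambda(\zeta)I$ from
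$P_\zeta$. By the uniqueness in Theorem~\ref{extension},
\begin{equation}\label{pencil}
P_\zeta^2=b(\zeta)C+b'(\zeta)I
\end{equation}
for a quadratic form $b'$. In particular, $P_\zeta$ commutes with $C$, and it
preserves $\R^{n+1}$ and $\C$.

Let $\zeta\ne0$ be null for $b$. Then $P_\zeta k_1$ is a null normal of $M_1$.
The plane $L$ that it spans with $k_1$ is invariant under $P_\zeta$, and
$P_\zeta$ is not scalar on it. There the form $P_\zeta$ vanishes, so
$\chi\in i\R\zeta$. The formulas for $P_\zeta k_2$ and $P_\zeta k_4$ show that
$K_2$ and $K_4$ are eigenlines. By \eqref{pencil}, their eigenvalues are
opposite and nonzero. So $P_\zeta$ is traceless on $\C$, with eigenvector
$z(k_2)$.

Using both null directions, we get $P_\zeta z=\mu(\zeta)\bar z$ for a real
linear isomorphism $\mu$, and $b'=|\mu|^2$. We also see that every
$P_\zeta k_1$ is of the form $\xi'$, with $\xi\in N_1$. So \eqref{p0} and
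\eqref{chi} give
\begin{equation}\label{bmu}
b(\zeta,\zeta')=\re(\bar\zeta\mu(\zeta')).
\end{equation}

Diagonalize $b$ and $b'$ simultaneously. After scaling $h$ and rotating $\C$,
there is a $b$-orthogonal basis $\zeta_0,\zeta_1$ with
\[
b(\zeta_0)=1,\quad b(\zeta_1)=-1,\quad\mu(\zeta_0)=ia,\quad\mu(\zeta_1)=1,
\quad a>0 .
\]
We choose it with $\la P_{\zeta_1}k_1,k_3\ra<0$. By \eqref{pencil}, the
operators $P_j=P_{\zeta_j}$ have the form \eqref{P}. The last assertion
follows from \eqref{bmu} with $\zeta'=\zeta_1$.
\end{proof}

Along a leaf $S_1$ we can now write
\begin{equation}\label{leaf}
\xi'=tP_0k_1+P_1k_1+\eta,\qquad |\eta|^2=1-t^2,\qquad \chi\sqrt q=1+iat,
\end{equation}
where $\eta$ lies in a fixed $m$-dimensional subspace of $\R^{n+1}$. Changing
the sign of $z$ if necessary, we see that every $S_1$ meets the level
$\theta=0$. On that level $|f|^2=b(i)>0$. Hence
\[
Y=\{y\in S^n:(y,1)\in M_2\}
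\]
is a compact submanifold. Its normal vectors at $y$ are the
$\R^{n+1}$-components of the vectors of $\cB$.

\begin{lemma}\label{slice}
For every normal vector $\nu$ of $Y$ at $y$,
\begin{equation}\label{rel}
\la(D-D^2)y,y\ra=0,\quad \la(D+D^2)\nu,\nu\ra=0,\quad \la Cy,\nu\ra=0,
\end{equation}
and the form $(a^2+C)^{1/2}R$ vanishes at $y$ and at $\nu$. The shape operator
$\bar A_\nu$ of $Y$ has characteristic polynomial
\begin{equation}\label{Ychar}
t^{m'+1}\bigl(t^2-2r(\nu)t-\sigma(\nu)\bigr)^{m-1},\qquad
r(\nu)=\frac{\la Dy,\nu\ra}{C(y)},\quad\sigma(\nu)=\frac{C(\nu)}{C(y)} .
\end{equation}
\end{lemma}

\begin{proof}
The assertions about $y$ follow from Lemma~\ref{Clifford} and $C(k_2,\cB)=0$.

The forms $P_1-C$ and $P_0$ vanish on the level $\theta=0$ in $M_4$. Their
gradients at $k_4$ are therefore in $\R k_4+\cA+\R\Lambda^{-1}f$. The last two
summands are orthogonal to $\cB$, and by \eqref{iso} to $z(k_4)$. Pairing with
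$z(k_4)$ determines the coefficients of $k_4$, and we get
\begin{equation}\label{onB}
P_1=C-Q,\qquad P_0=0\qquad\text{as forms on }\cB .
\end{equation}
This gives the assertions about $\nu$.

Use $w=(y,1)$ as the base vector of $M_2$, and identify $\nu$ with the vector
of $\cB$ above it. By \eqref{h} and \eqref{p0}, the forms $r$ and $\sigma$ of
\eqref{cubic} are given by \eqref{Ychar}. The operator $\bar A_\nu$ is the
compression of $A_\nu$ to $f^\perp$. For null $\nu$, it has eigenspaces
$E_1\cap f^\perp$ and $E_3\cap f^\perp$ and kernel $E_4+\R\Lambda^{-1}f$, by
\eqref{iso}. So \eqref{Ychar} holds on the null cone of $\cB$. We shall show
that
\[
\Omega(\nu)=\bar A_\nu^3-2r(\nu)\bar A_\nu^2-\sigma(\nu)\bar A_\nu
\]
vanishes there together with its first derivatives. This cubic is then
divisible by $Q^2$, hence zero, and \eqref{Ychar} follows.

It suffices to check, for every $\nu\in\cB$, that the diagonal blocks of
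$\bar A_\nu$ are the derivatives in the direction $\nu$ of the three roots. On
the kernel, apply \eqref{pert} to $\bar A$. The two terms of the sum have
opposite signs. Since $m'>m-1$, either can be made zero by a choice of
direction. So this block vanishes, as in Lemma~\ref{AB}.

For the block $E_1\cap f^\perp$, we may rescale $w$, since the assertion is
homogeneous. By \eqref{leaf}, take
\[
w=k_1+P_1k_1+\eta\in K_2,\qquad w'=-k_1+P_1k_1+\eta\in K_4 .
\]
The eigenvalue of $A_{w'}$ on $E_1$ is $-1$. From $C(w)+C(w')=4$ we get
$C(w)(1+r(w'))=2$. As $\eta$ varies, $w$ traces a unit sphere tangent to
$E_1\cap f^\perp$, with acceleration $-\eta$. By \eqref{onB}, the block of
$\bar A_\nu$ is the scalar
\[
-\la\nu,\eta\ra=\tfrac12\la\nu,(I+P_1)(w-w')\ra
=\frac{r(\nu)-\sigma(w',\nu)}{1+r(w')} .
\]
This is the derivative of the root $-1$ of $t^2-2rt-\sigma$. The block
$E_3\cap f^\perp$ is treated in the same way, using $S_3$.
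\end{proof}

\begin{theorem}\label{main}
Let $M$ be a compact connected proper Dupin hypersurface in $S^n$ with four
principal curvatures whose multiplicities are not all equal. Then $M$ is Lie
equivalent to some $M(\Phi,D,R,a)$.
\end{theorem}

\begin{proof}
By Theorem~\ref{caseA} we may assume that we are in the situation of this
section. Replace $Y$ by one of its components. By \eqref{rel}, the flow
$e^{tC}$ preserves the cone over $Y$, and hence the cone of its normal
vectors. So a form that commutes with $C$ and vanishes on one of these cones
still does so after multiplication by a function of $C$.

Put $H=(I+D)^{1/2}$ and $X=C^{-1}(D-D^2)$. Then $H^{-2}=I-X$, and $X$ vanishes
on $Y$. Hence $Y^\flat=H^{-1}Y$ lies in $S^n$. Its normal vectors are the
$H\nu$. The vector $\nu_0=Xy$ is normal to $Y$, and the metric of $Y^\flat$
corresponds to $I+\bar A_{\nu_0}$. From \eqref{rel} we obtain
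\begin{equation}\label{nu0}
\sigma(\nu_0,\nu)=r(\nu),\qquad 1+r(\nu_0)=1/C(y),\qquad C(\nu)=|H\nu|^2 .
\end{equation}
The principal curvatures of $Y^\flat$ for $H\nu$ are the roots of
$\det(t-\bar A_{\nu-t\nu_0})$. By \eqref{nu0},
\begin{equation}\label{straight}
t^2-2t\,r(\nu-t\nu_0)-\sigma(\nu-t\nu_0)=\bigl(t^2-|H\nu|^2\bigr)/C(y).
\end{equation}
So for every unit normal they are $1,0,-1$, with multiplicities
$m-1,m'+1,m-1$.

The tubes over $Y^\flat$ thus have constant principal curvatures. By
\cite{Mu}, $Y^\flat$ and its unit normals form the set $\{\Phi^\flat=1\}$, for
a solution $\Phi^\flat$ of \eqref{CM} with multiplicities $(m-1,m'+1)$. When
$m=1$, this set is a pair of orthogonal great spheres.

We have
\[
H^{-1}DH^{-1}=X,\qquad HDH=D+D^2,\qquad H^{\pm1}RH^{\pm1}=C^{\pm1/2}R .
\]
By Lemma~\ref{slice}, $D$ and $R$ lie in $\cI_2(\Phi^\flat)$. Define $\Phi$ by
\eqref{flat}. Then $\Phi,D,R,a$ satisfy (i) and (ii).

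Let $(x,z)\in K_1$ at a point of $M$ over $y\in Y$. Up to scale,
$x=\nu+\lambda y$, where $\lambda^2-2r(\nu)\lambda-\sigma(\nu)=0$. Then
\[
Hx=H(\nu+\lambda\nu_0)+\lambda H^{-1}y ,
\]
and $|H(\nu+\lambda\nu_0)|=|\lambda|$ by \eqref{straight}. So
$\Phi^\flat(Hx)=0$, and therefore $\Phi^\flat(C^{1/4}x)=0$. By \eqref{leaf},
these points fill an open subset of $M_1$. Together with
Lemma~\ref{Clifford}, this shows that $M_1$ lies in the set $\cZ$ of
\eqref{Z}. The two have the same dimension, so $M_1$ is a component of $\cZ$.
Its Legendre lift is that of $M$, and Theorem~\ref{exist} completes the proof.
\end{proof}

\begin{corollary}\label{isotopy}
If $n\ne5,7,9,13$, every compact connected proper Dupin hypersurface in $S^n$
is isotopic, through such hypersurfaces, to an isoparametric hypersurface.
\end{corollary}

\begin{proof}
For $g\le2$, the hypersurface is M\"obius equivalent to an isoparametric one
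\cite{CR}, and every M\"obius transformation can be joined to an isometry in
the M\"obius group. The case $g=6$ does not occur. For $g=4$ we apply
Theorem~\ref{main} and scale $(D,a)$ to zero. For $g=3$ we apply \cite{Mi1}
and take a constant path. In both cases we obtain a path of proper Dupin
Legendre submanifolds that ends at an isoparametric one.

It remains to choose the point spheres along the path. They are given by a
timelike vector that has negative inner product with $g$ consecutive focal
submanifolds $M_{j+1},\dots,M_{j+g}$. These inequalities define an open convex
set. It contains no null vector, by Lemma~\ref{top}(d), whose proof also
applies for $g=3$.

For each $j$, and at each point of the path, this set contains a vector of
$\C$. For isoparametric hypersurfaces this is clear. For $M(\Phi,D,R,a)$, use
the four choices $z^2\in\pm\R^+(1\pm ia')$ in the proof of
Theorem~\ref{exist}. So the set consists of timelike vectors. We can choose
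one of them continuously along the path, starting with the vector given by $M$
and ending with a vector of $\C$. The resulting hypersurfaces are embedded by
\cite{Th}, and the last is a M\"obius image of an isoparametric hypersurface.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bi}
Birkhoff, G.: Linear transformations with invariant cones.
Amer. Math. Monthly \textbf{74}, 274--276 (1967)

\bibitem{Ce1}
Cecil, T.E.: Lie sphere geometry, 2nd edn. Springer, New York (2008)

\bibitem{Ce2}
Cecil, T.E.: Taut and Dupin submanifolds (updated version).
arXiv:2609.12152 (2026)

\bibitem{CCJ1}
Cecil, T.E., Chi, Q.S., Jensen, G.R.: Isoparametric hypersurfaces with four
principal curvatures. Ann. of Math. \textbf{166}, 1--76 (2007)

\bibitem{CCJ2}
Cecil, T.E., Chi, Q.S., Jensen, G.R.: Dupin hypersurfaces with four principal
curvatures, II. Geom. Dedicata \textbf{128}, 55--95 (2007)

\bibitem{CCJ3}
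Cecil, T.E., Chi, Q.S., Jensen, G.R.: On Kuiper's question whether taut
submanifolds are algebraic. Pacific J. Math. \textbf{234}, 229--247 (2008)

\bibitem{CR}
Cecil, T.E., Ryan, P.J.: Focal sets, taut embeddings and the cyclides of
Dupin. Math. Ann. \textbf{236}, 177--190 (1978)

\bibitem{Chi}
Chi, Q.S.: Isoparametric hypersurfaces with four principal curvatures, IV.
J. Differential Geom. \textbf{115}, 225--301 (2020)

\bibitem{FKM}
Ferus, D., Karcher, H., M\"unzner, H.F.: Cliffordalgebren und neue
isoparametrische Hyperfl\"achen. Math. Z. \textbf{177}, 479--502 (1981)

\bibitem{GH}
Grove, K., Halperin, S.: Dupin hypersurfaces, group actions and the double
mapping cylinder. J. Differential Geom. \textbf{26}, 429--459 (1987)

\bibitem{Im}
Immervoll, S.: On the classification of isoparametric hypersurfaces with four
distinct principal curvatures in spheres. Ann. of Math. \textbf{168},
1011--1024 (2008)

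\bibitem{Mi1}
Miyaoka, R.: Compact Dupin hypersurfaces with three principal curvatures.
Math. Z. \textbf{187}, 433--452 (1984)

\bibitem{Mi2}
Miyaoka, R.: Dupin hypersurfaces and a Lie invariant.
Kodai Math. J. \textbf{12}, 228--256 (1989)

\bibitem{MO}
Miyaoka, R., Ozawa, T.: Construction of taut embeddings and Cecil--Ryan
conjecture. In: Geometry of manifolds (Matsumoto, 1988), pp. 181--189.
Academic Press, Boston (1989)

\bibitem{Mu}
M\"unzner, H.F.: Isoparametrische Hyperfl\"achen in Sph\"aren, I and II.
Math. Ann. \textbf{251}, 57--71 (1980) and \textbf{256}, 215--232 (1981)

\bibitem{Pi}
Pinkall, U.: Dupin hypersurfaces. Math. Ann. \textbf{270}, 427--440 (1985)

\bibitem{PT}
Pinkall, U., Thorbergsson, G.: Deformations of Dupin hypersurfaces.
Proc. Amer. Math. Soc. \textbf{107}, 1037--1043 (1989)

\bibitem{So}
Solomon, B.: Quartic isoparametric hypersurfaces and quadratic forms.
Math. Ann. \textbf{293}, 387--398 (1992)

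\bibitem{St}
Stolz, S.: Multiplicities of Dupin hypersurfaces.
Invent. Math. \textbf{138}, 253--279 (1999)

\bibitem{Th}
Thorbergsson, G.: Dupin hypersurfaces.
Bull. London Math. Soc. \textbf{15}, 493--498 (1983)

\end{thebibliography}

\end{document}
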